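# Every countable unitary braided tensor category is the center of a bicommutant category and the Connes invariant of a II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal V$ be a unitary braided tensor category with countably many simple objects. We construct a bicommutant category whose Drinfeld center is the Hilbert space completion of $\mathcal V$. This applies to every unitary modular tensor category, whatever its Witt class. We also construct a McDuff II₁ factor whose categorical Connes invariant $\tilde\chi$ is $\mathcal V$. Both results come from an infinite tensor product formed with the braided interchange law of Morrison and Penneys.

## 1. Introduction

Throughout, $\mathcal V$ is a rigid C\*-tensor category with simple unit, direct sums, subobjects and a unitary braiding $c$. We assume it has countably many isomorphism classes of simple objects. It may be infinite or degenerate. We write $\mathrm{Hilb}(\mathcal V)$ for its completion under countable orthogonal direct sums.

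### Two realization problems

**Bicommutant categories.** Let $\mathrm{Bim}(R)$ be the tensor category of separable Hilbert bimodules over a hyperfinite factor $R$. The commutant $\mathcal T'$ of a tensor subcategory $\mathcal T$ consists of bimodules $Z$ with a unitary half-braiding. This is a natural family $e_W:Z\boxtimes W\to W\boxtimes Z$, for $W\in\mathcal T$, satisfying the hexagon identity
$$e_{W\boxtimes W'}=(1\boxtimes e_{W'})(e_W\boxtimes1).$$
If $\mathcal T$ is closed under conjugation and the canonical functor $\mathcal T\to\mathcal T''$ is an equivalence, then $\mathcal T$ is a *bicommutant category* [H1, HP1, HP2].

Henriques introduced these categories to say what Chern–Simons theory assigns to a point. His criterion is that the Drinfeld center $\mathcal Z(\mathcal T)$ should be the modular category of the theory. This raises the problem of which braided categories occur as $\mathcal Z(\mathcal T)$. The best previous results I know are as follows.

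- For a unitary fusion category $\mathcal C$, the category $\mathrm{Hilb}(\mathcal Z(\mathcal C))$ occurs [HP1, HPT]. These examples are Witt trivial.
- The representation category of a completely rational conformal net occurs [H2]. Reaching all unitary modular categories this way would require the open reconstruction conjecture for conformal nets.
- Kong and Zheng [KZ] realize every modular category as the center of an *enriched* monoidal category in the sense of [MP]. This changes the notion of center.

**The Connes invariant.** Popa defined the category $\tilde\chi(N)$ of finite index, approximately inner, centrally trivial bimodules of a II₁ factor $N$. Chen, Jones and Penneys [CJP] gave it a unitary braiding. It extends Connes' group $\chi(N)$ and Jones' quadratic form $\kappa$. They realized $\mathcal Z(\mathcal C)$ as $\tilde\chi(N)$ for every unitary fusion category $\mathcal C$. In 2026, Chen [Ch] realized $\mathrm{Rep}(G)$ for finite groups $G$, which gave the first non-modular examples.

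### Results

**Theorem A.** *Let $R$ be the hyperfinite factor of type* II₁, II$_\infty$ *or* III₁. *There is a bicommutant category $\mathcal T$, full in $\mathrm{Bim}(R)$, with a unitary braided equivalence $\mathcal Z(\mathcal T)\simeq\mathrm{Hilb}(\mathcal V)$.*

**Theorem B.** *There is a McDuff* II₁ *factor $N$ with separable predual and a unitary braided equivalence $\tilde\chi(N)\simeq\mathcal V$.*

For example, the Fibonacci and Ising categories are Connes invariants. Taking $\mathcal V$ pointed shows that every countable abelian group with a circle-valued quadratic form is some $(\chi(N),\kappa)$.

Theorem A uses the published definition of a bicommutant category. The positive structure required in [HP2] is inherited from $\mathrm{Bim}(R)$. We do not claim that $\mathcal T$ has an absorbing object, is dualizable in a higher category, or comes from a conformal net.

### Method

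Morrison and Penneys [MP] showed that a braiding suffices to define a $\mathcal V$-enriched tensor product, through a braided interchange law. Applying $\mathcal V(1,-)$ then gives an ordinary monoidal category with a braided functor from $\mathcal V$ to its center. We apply this idea to infinitely many enriched endomorphism algebras $\bar X\otimes X$, arranged in infinitely many infinite columns. The result is a II₁ factor $M$ on which $\mathcal V$ acts by bimodules. The main work is to show that, for a suitable $\mathcal T\subset\mathrm{Bim}(M)$, the central functor exhausts the center.

The finite-dimensional algebras we use are those of the braided spin systems of [JNP]. Their superselection sectors in a pure state are computed in [JNP, FLPS]. We use the trace instead.

Proposition 2.1 is a version, for bimodules of infinite index, of the centralizing structure of [CJP]. Lemma 2.2 adapts the absorbing object arguments of [HP1, H2]. Lemma 3.1 is a braided law of large numbers in the spirit of [GK]. The use of spectral gap in Section 7 follows [Po, CJP].

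## 2. Central vectors and half-braidings

Let $(M,\tau)$ be a II₁ factor with separable predual. Brackets $[\,\cdot\,]$ denote closed linear span. A vector in a bimodule is *bounded* if it is both left and right bounded. We write $\langle\xi,\xi'\rangle_M$ for the right $M$-valued inner product, so that
$$\langle\xi\boxtimes\eta,\xi'\boxtimes\eta'\rangle=\langle\eta,\langle\xi,\xi'\rangle_M\,\eta'\rangle.$$

For a von Neumann subalgebra $A\subset M$, let $\mathbb E_A$ be the trace-preserving expectation. Let $H^A$ be the space of $A$-central vectors of a bimodule $H$, and let $\Pi_A$ be the projection onto it. Put $B=A'\cap M$. We use four standard facts.

**(F1)** The vector $\Pi_A\xi$ lies in the closed convex hull of the vectors $u\xi u^*$, with $u\in A$ unitary. Bounded vectors are dense in $H^A$. Indeed, the left and right densities of a central vector are affiliated with $B$, and one cuts by their spectral projections.

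**(F2)** The space $Z_1\boxtimes_BZ_2$ carries an $M$–$A$ bimodule structure from the first factor and a commuting $A$–$M$ structure from the second. The projections onto their $A$-central vectors are $\Pi_A\boxtimes1$ and $1\boxtimes\Pi_A$.

**(F3)** Inner products of bounded vectors in $H^A$ lie in $B$. Hence $\eta\boxtimes x\mapsto\eta x$ is a unitary
$$H^A\boxtimes_BL^2M\cong[H^AM].$$
On the left, $B$ acts through the first factor and $A$ through the second. In particular, $H=[H^AM]$ if and only if $H$ embeds, as an $A$–$M$ bimodule, in a multiple of $L^2M$.

**(F4)** Suppose a separable bimodule is the closed span of the ranges of bounded bimodule maps from $K$. Then it embeds isometrically in $K^{\oplus\infty}$, by polar decomposition.

Now suppose $A_1\subset A_2\subset\cdots$ have weakly dense union in $M$. Put $B_n=A_n'\cap M$, and assume $B_n'\cap M=A_n$. Define two full subcategories of $\mathrm{Bim}(M)$:
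$$\mathcal T=\Big\{Y:\ \bigcup_nY^{B_n}\text{ is dense in }Y\Big\},$$
$$\mathcal L=\big\{H:\ H=[H^{A_n}M]=[MH^{A_n}]\text{ for all }n\big\}.$$
Both contain $L^2M$ and are closed under conjugates, subobjects and countable sums. They are also closed under $\boxtimes$, because the product of two bounded central vectors is central.

**Proposition 2.1.** *For $H\in\mathcal L$ and $Y\in\mathcal T$ there is a unique unitary bimodule map $\beta_{H,Y}:H\boxtimes Y\to Y\boxtimes H$ such that*
$$\beta_{H,Y}(\eta\boxtimes\xi)=\xi\boxtimes\eta$$
*for all $n$ and all bounded $\eta\in H^{A_n}$, $\xi\in Y^{B_n}$. It is natural and satisfies the hexagon identity in each variable.*

*Proof.* Take bounded $\xi,\xi'\in Y^{B_n}$ and $\eta,\eta'\in H^{A_n}$. Then $\langle\xi',\xi\rangle_M\in A_n$ and $\langle\eta',\eta\rangle_M\in B_n$. So for $y\in M$,
$$\langle\xi'\boxtimes\eta',\xi\boxtimes\eta y\rangle=\tau\big(\langle\eta',\eta\rangle_M\langle\xi',\xi\rangle_M\,y\big)=\langle\eta'\boxtimes\xi',\eta\boxtimes\xi y\rangle.$$
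Thus $\sigma_n(\xi\boxtimes\eta y)=\eta\boxtimes\xi y$ defines a right $M$-linear isometry. It is left $A_n$-linear, since $\eta\boxtimes x\xi=x\eta\boxtimes\xi$ for $x\in A_n$.

The domain of $\sigma_n$ is spanned by the spaces $\xi\boxtimes H$ with $\xi\in Y^{B_n}$ bounded. Since $H=[H^{A_{n+1}}M]$ and $H^{A_{n+1}}\subset H^{A_n}$, the map $\sigma_{n+1}$ extends $\sigma_n$. Together these maps define an isometric bimodule map $\sigma:Y\boxtimes H\to H\boxtimes Y$. It is onto because $H=[MH^{A_n}]$ for every $n$.

Put $\beta=\sigma^{-1}$. Uniqueness, naturality and both hexagons hold on products of bounded central vectors, and these generate the bimodules involved. ∎

The next lemma pins down half-braidings. For a subalgebra $B$, put $K_B=L^2M\boxtimes_BL^2M$ and $k=1\boxtimes1$. The vector $k$ is bounded and $B$-central, and $\langle k,xk\rangle_M=\mathbb E_B(x)$.

**Lemma 2.2.** *Let $A\subset M$ be any von Neumann subalgebra and $B=A'\cap M$. Let $\mathcal S\subset\mathrm{Bim}(M)$ be a full tensor subcategory containing $K_B$, and let $(Z,e)\in\mathcal S'$. Then $Z=[Z^AM]=[MZ^A]$. Moreover,*
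$$e_W(\zeta\boxtimes\omega)=\omega\boxtimes\zeta$$
*for all $W\in\mathcal S$, all $\zeta\in Z^A$ and all bounded $\omega\in W^B$.*

*Proof.* Write $K=K_B$. For $a\in A$, the maps $x\boxtimes y\mapsto xa\boxtimes y$ and $x\boxtimes y\mapsto x\boxtimes ay$ are bimodule endomorphisms of $K$. By naturality, the unitary
$$e_K:Z\boxtimes_BL^2M\longrightarrow L^2M\boxtimes_BZ$$
therefore intertwines both structures in (F2).

For the second structure, the source embeds in a multiple of $L^2M$, and the target contains $1\boxtimes Z\cong Z$. So $Z=[Z^AM]$ by (F3). The first structure gives $Z=[MZ^A]$ in the same way.

Next consider the vectors that are $A$-central for both structures. Since $(L^2M)^A=L^2B$, they form $Z^A\boxtimes k$ in $Z\boxtimes K$, and $k\boxtimes Z^A$ in $K\boxtimes Z$. Hence
$$e_K(\zeta\boxtimes k)=k\boxtimes\phi(\zeta)$$
for a unitary $\phi$ on $Z^A$.

The map $L^2M\to W$, $y\mapsto\omega y$, is bounded and $B$–$M$ bimodular. Tensoring it with $L^2M$ over $B$ gives a bimodule map $K\to K\boxtimes W$ sending $k$ to $k\boxtimes\omega$. Naturality for this map, followed by the hexagon identity, gives
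$$k\boxtimes\omega\boxtimes\phi(\zeta)=e_{K\boxtimes W}(\zeta\boxtimes k\boxtimes\omega)=k\boxtimes e_W(\phi(\zeta)\boxtimes\omega).$$
The map $k\boxtimes(\cdot)$ is isometric and $\phi$ is onto, so the formula follows. ∎

**Corollary 2.3.** *The functor $H\mapsto(H,\beta_{H,-})$ is a tensor equivalence $\mathcal L\to\mathcal T'$.*

*Proof.* For $m\ge n$ and $x,y\in A_m$, the vector $xky\in K_{B_n}$ is $B_m$-central. So $K_{B_n}\in\mathcal T$. Applying Lemma 2.2 to each $A_n$ shows that any $(Z,e)\in\mathcal T'$ has $Z\in\mathcal L$ and $e=\beta_{Z,-}$. The rest is Proposition 2.1. ∎

## 3. The infinite braided tensor product

We take $\mathcal V$ strict and write tensor products of objects by juxtaposition. Let $d$ and $\mathrm{Tr}$ be the dimension and the spherical trace. For $U\ne0$, let $\rho:1\to\bar UU$ and $\bar\rho:1\to U\bar U$ be standard duality morphisms, rescaled to be isometries. The normalized left partial trace of $f\in\mathcal V(Ua,Ub)$ is
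$$\mathrm{ptr}_U(f)=(\rho^*\otimes1)(1_{\bar U}\otimes f)(\rho\otimes1).$$
The map $f\mapsto1_U\otimes\mathrm{ptr}_U(f)$ is an orthogonal projection for the trace inner product. Right partial traces are defined using $\bar\rho$. We normalize 2-norms so that adding identity strands $U$ preserves them.

**Lemma 3.1 (averaging).** *For $f\in\mathcal V(Ua,Ub)$ and $m\ge1$, there are unitaries $u_1,\dots,u_m\in\mathrm{End}(U^m)$ such that*
$$\Big\|\frac1m\sum_{j=1}^m(u_j\otimes1_b)(1_{U^{m-1}}\otimes f)(u_j^*\otimes1_a)-1_{U^m}\otimes\mathrm{ptr}_U(f)\Big\|_2\le\frac{\|f\|_2}{\sqrt m}.$$
*The mirror statement holds for right partial traces.*

*Proof.* Subtracting $1_U\otimes\mathrm{ptr}_U(f)$, we may assume $\mathrm{ptr}_U(f)=0$. For each $j$ put $W=U^{j-1}$ and $u_j=1_{U^{m-j}}\otimes c_{W,U}$. The $j$th summand is $1_{U^{m-j}}\otimes g_j$, where
$$g_j=(c_{W,U}\otimes1)(1_W\otimes f)(c_{W,U}^{-1}\otimes1).$$
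Naturality of $c$ gives
$$(1_{\bar U}\otimes c_{W,U}^{-1})(\rho\otimes1_W)=(c_{W,\bar U}\otimes1_U)(1_W\otimes\rho).$$
Hence the partial trace of $g_j$ over its first strand is $1_W\otimes\mathrm{ptr}_U(f)=0$. Every earlier summand is the identity on that strand and on all strands to its left. So the summands are pairwise orthogonal, and each has norm $\|f\|_2$. ∎

### The factor

Choose a sequence $X_1,X_2,\dots$ of objects of the form $1\oplus a$, in which each simple $a$ from a fixed set of representatives occurs infinitely often. Order the set of *sites* $\Lambda=\mathbb N\times\mathbb N$ lexicographically, where $\mathbb N=\{1,2,\dots\}$. Put $X_{(i,j)}=X_j$. The $i$th *column* is $\Lambda_i=\{i\}\times\mathbb N$. We also write $\Lambda_I$, $\Lambda_{\le n}$ and $\Lambda_{>n}$ for the corresponding unions of columns.

For sites $p>q$, identify $X_pX_q$ with $X_qX_p$ by $c_{X_p,X_q}$, and use its inverse in the other direction. These exchanges satisfy the Coxeter relations. The relation for three sites is naturality of $c$, applied to the largest site passing the other two. So all orderings of a finite set $E\subset\Lambda$ give canonically identified tensor products, which we denote by $X_E$. For disjoint $E$ and $F$, the resulting identification $X_EX_F=X_{E\sqcup F}$ is the iterated braided interchange. Write $1_E$ for the identity of $X_E$.

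Naturality of $c$ gives the following rule. Suppose each site of $F$ is either smaller than all of $E$ or larger than all of $E$. Then
$$x\otimes1_F=1_F\otimes x\qquad\text{for all }x\in\mathrm{End}(X_E).\tag{1}$$

Form the inductive limit of the spaces $\mathcal V(X_Ea,X_Eb)$ along the maps $f\mapsto1_F\otimes f$. We call its elements *local*, and say that such an $f$ is *supported* on $E$. The traces $\mathrm{Tr}/d(X_E)$ are compatible with these maps.

Let $\mathcal M(a,a)$ be the tracial von Neumann completion, and let $\mathcal M(a,b)$ be the corresponding corner of $\mathcal M(a\oplus b,a\oplus b)$. The map $f\mapsto f\otimes1_{a'}$ scales traces by $d(a')$, so it extends normally. For $S\subset\Lambda$, let $\mathcal M_S(a,b)$ be the weak closure of the local elements supported in $S$. In particular $\mathcal M_\emptyset=\mathcal V$.

We abbreviate $\mathcal M_{\Lambda_{\le n}}$ and $\mathcal M_{\Lambda_{>n}}$ to $\mathcal M_{\le n}$ and $\mathcal M_{>n}$. Set
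$$M=\mathcal M(1,1),\quad M_S=\mathcal M_S(1,1),\quad A_n=M_{\Lambda_{\le n}},\quad B_n=M_{\Lambda_{>n}},\quad P=\bigvee_iM_{\Lambda_i}.$$
Thus $A_0=\mathbb C$ and $B_0=M$. The space $L^2\mathcal M(a,b)$ is an $M$-bimodule through $x\cdot f\cdot y=(x\otimes1_b)f(y\otimes1_a)$. Put
$$H_a=L^2\mathcal M(1,a).$$

By (1), elements of $\mathcal M_{>n}(a,b)$ are $A_n$-central and elements of $\mathcal M_{\le n}(a,b)$ are $B_n$-central. Likewise, elements supported outside $\Lambda_i$ are $M_{\Lambda_i}$-central.

### Relative commutants

For $r\ge0$, let $D_{i,r}\subset M_{\Lambda_i}$ be the von Neumann algebra generated by the elements $y\otimes1_E$. Here $E=\{(i,j):j\le r\}$, the set $F\subset\Lambda_i\setminus E$ is finite, and $y\in\mathrm{End}(X_F)$. In particular $D_{i,0}=M_{\Lambda_i}$.

**Lemma 3.2.** *Let $I\subset\mathbb N$, and let $r_i\ge0$ for $i\in I$. The vectors of $L^2\mathcal M(a,b)$ that are central for all $D_{i,r_i}$, $i\in I$, form $L^2\mathcal M_S(a,b)$, where*
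$$S=\{(i,j):i\notin I\text{ or }j\le r_i\}.$$

*Proof.* First fix one pair $(i,r)$, with $E$ as above. Let $G$ be finite with $G\cap\Lambda_i=E$. By (1), a generator $y\otimes1_E$ of $D_{i,r}$ equals $y\otimes1_G$ in $M$. So every element supported on $G$ is $D_{i,r}$-central.

Any local $f$ is supported on some $F\sqcup G$, with $G$ of this kind and $F\subset\Lambda_i\setminus E$. Choose disjoint lists $F_2,\dots,F_m$ in $\Lambda_i\setminus(E\cup F)$ carrying the same objects as $F$. Use the ordering $(F_m,\dots,F_2,F,G)$ and apply Lemma 3.1 with $U=X_F$. The unitaries $u_j\otimes1_G$ lie in $D_{i,r}$. Letting $m\to\infty$ gives
$$\Pi_{D_{i,r}}f=\mathrm{ptr}_{X_F}(f),$$
which is supported on $G$.

The projections for different columns commute, because the algebras do. Given a local $f$, apply the finitely many projections whose columns meet its support. The result is supported in $S$, and so is central for all the algebras. The lemma follows by density. ∎

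**Corollary 3.3.**

1. *$H_a^{A_n}=L^2\mathcal M_{>n}(1,a)$, $\ A_n'\cap M=B_n$, and $B_n'\cap M=A_n$.*
2. *The $P$-central elements of $\mathcal M(a,b)$ are exactly $\mathcal V(a,b)$.*
3. *For $I\neq\emptyset$ and $a\ne0$, the algebra $\mathcal M_{\Lambda_I}(a,a)$ is a hyperfinite* II₁ *factor.*

*Proof.* The first two statements follow from Lemma 3.2 with all $r_i=0$, together with the centrality statements above.

For the third, we may assume $1\subset a$, since the claim passes to corners. A central element $z$ is $P$-central, so it lies in the center of $\mathrm{End}(a)$. It therefore acts by a scalar $z_b$ on each simple $b\subset a$. Choose $p\in\Lambda_I$ with $X_p\cong1\oplus b$. There is a nonzero morphism $X_p\to X_pb$, and $z$ commutes with it, so $z_b=z_1$. Thus the algebra is a factor. It is hyperfinite by construction. It is infinite-dimensional because $1\oplus1$ labels infinitely many sites. ∎

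So Section 2 applies and defines $\mathcal T$ and $\mathcal L$. By comparison of projections in $\mathcal M_{\Lambda_I}(1\oplus a,1\oplus a)$, there are $\lceil d(a)\rceil$ elements $\eta_j\in\mathcal M_{\Lambda_I}(1,a)$ with $\sum_j\eta_j\eta_j^*=1_a$. We call them a *basis supported in $\Lambda_I$*. In particular $H_a$ has right dimension $d(a)$, and the bounded right $M$-linear maps $H_a\to H_b$ are exactly the elements of $\mathcal M(a,b)$.

**Proposition 3.4.** *The assignment $a\mapsto H_a$ is a fully faithful unitary tensor functor $\mathcal V\to\mathcal T\cap\mathcal L$. It sends $c_{a,b}$ to $\beta_{H_a,H_b}$. Every bounded $P$–$M$ bimodule map $H_a\to H_b$ is $M$–$M$ bimodular.*

*Proof.* Full faithfulness and the last assertion follow from Corollary 3.3(2). The map
$$\mu:H_a\boxtimes H_b\to H_{ab},\qquad\mu(\eta\boxtimes\xi)=(\eta\otimes1_b)\,\xi,$$
is isometric, bimodular, natural and associative. It is onto because products of two bases form a basis.

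Local vectors are $B_n$-central for large $n$, so $H_a\in\mathcal T$. A basis supported in $\Lambda_{>n}$ shows that $H_a=[H_a^{A_n}M]$. Frobenius reciprocity,
$$\xi\mapsto d(a)^{1/2}(\xi^*\otimes1_{\bar a})(1\otimes\bar\rho),$$
identifies $\overline{H_a}$ with $H_{\bar a}$. It follows that $H_a\in\mathcal L$, and that the elements of $\mathcal M(1,a)$ are bounded on both sides.

To compute the braiding, let $U=X_E$ and $W=X_F$, with $E\subset\Lambda_1$ and $F\subset\Lambda_{>1}$. Take $\eta:W\to Wa$ and $\xi:U\to Ub$. Such vectors $\eta\boxtimes\xi$ generate $H_a\boxtimes H_b$ as a bimodule. In the ordering $UW$, the element $\eta$ is $1_U\otimes\eta$, and $\xi$ is
$$(c_{W,U}\otimes1_b)(1_W\otimes\xi)c_{W,U}^{-1}=(1_U\otimes c_{W,b}^{-1})(\xi\otimes1_W).$$
Therefore
$$\mu(\eta\boxtimes\xi)=(1_U\otimes c_{Wa,b}^{-1})(\xi\otimes\eta),\qquad\mu(\xi\boxtimes\eta)=(1_U\otimes c_{W,b}^{-1}\otimes1_a)(\xi\otimes\eta).$$
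Since $c_{Wa,b}=(c_{W,b}\otimes1_a)(1_W\otimes c_{a,b})$, we get $\mu(\xi\boxtimes\eta)=(1\otimes c_{a,b})\,\mu(\eta\boxtimes\xi)$, as required. ∎

## 4. The bicommutant property

A *profile* is a set $S=\{(i,j):j\le h_i\}$ with $h_i\in\mathbb N$ and $h_i\to\infty$. Put $Q_S=M_S'\cap M$. We will apply Lemma 2.2 to the pairs $(M_S,Q_S)$.

**Lemma 4.1.** *Let $S$ be a profile, let $E=S\cap\Lambda_{\le n}$, and let $F\subset\Lambda_{\le n}\setminus S$ be finite. For $x\in\mathrm{End}(X_FX_E)$, let $x'\in\mathrm{End}(X_F)$ be its normalized right partial trace. Then*
$$\mathbb E_{Q_S}(x)=x'\otimes1_E.$$
*Moreover, $\mathbb E_{Q_S}(A_n)$ lies in $A_n$ and commutes with $M_{S\cup\Lambda_{>n}}$.*

*Proof.* For finite $G\subset\Lambda_{>n}$, rule (1) gives $x'\otimes1_E=x'\otimes1_{E\cup G}$ in $M$. So this element commutes with $M_{S\cup\Lambda_{>n}}$, and in particular lies in $Q_S$.

Since $h_i\to\infty$, we can choose disjoint lists $E_2,\dots,E_m$ in $S\cap\Lambda_{>n}$ carrying the same objects as $E$. In the ordering $(F,E,E_2,\dots,E_m)$, the element $x$ is $x\otimes1$ by (1). Also $1_F\otimes\mathrm{End}(X_E^m)\subset M_S$. The mirror form of Lemma 3.1 now shows that averages of $M_S$-conjugates of $x$ converge to $x'\otimes1_E$. This proves the formula. The last assertion follows by normality. ∎

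**Lemma 4.2.**

1. *For every profile $S$, we have $K_{Q_S}\in\mathcal L$.*
2. *For every $H\in\mathcal L$, the union of the spaces $H^{Q_S}$ over all profiles is dense in $H$.*

*Proof.* (1) Fix $n$, and put $U=X_{S\cap\Lambda_{\le n}}$. Regard $\zeta=\bar\rho\otimes1_U:U\to U\bar UU$ as a vector of $H_{\bar UU}$. By Lemma 4.1,
$$\langle\zeta,x\zeta\rangle_M=\mathbb E_{Q_S}(x)=\langle k,xk\rangle_M\qquad(x\in A_n).$$
So $[A_nkM]$ embeds in $H_{\bar UU}$ as an $A_n$–$M$ bimodule. Hence, for $m\le n$, it embeds in a multiple of $L^2M$ as an $A_m$–$M$ bimodule. These subspaces increase with $n$ and have dense union in $K_{Q_S}$. Thus $K_{Q_S}=[K_{Q_S}^{A_m}M]$ for every $m$. The other condition follows because $K_{Q_S}$ is isomorphic to its conjugate.

(2) Write $\Pi_{i,r}=\Pi_{D_{i,r}}$. By Lemmas 3.2 and 4.1, two statements hold in $L^2M$:

- $\Pi_{i,r}\to1$ strongly as $r\to\infty$.
- A vector that is central for $D_{i,h_i}$ for all $i\le n$ is central for $\mathbb E_{Q_S}(A_n)$.

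For $i\le n$, both statements involve only the $A_n$-bimodule structure. By (F3), they therefore hold in $H$.

Given $\eta\in H$ and $\varepsilon>0$, choose $h_i\ge i$ with $\|\eta-\Pi_{i,h_i}\eta\|<2^{-i}\varepsilon$. The projections commute, so $\eta'=\prod_i\Pi_{i,h_i}\eta$ is within $\varepsilon$ of $\eta$. It is central for every $\mathbb E_{Q_S}(A_n)$, and hence for $Q_S$. ∎

**Theorem 4.3.** *The canonical functor $\mathcal T\to\mathcal T''$ is an equivalence.*

*Proof.* By Corollary 2.3, this is the functor $\mathcal T\to\mathcal L'$ given by $Y\mapsto(Y,\beta_{-,Y}^{-1})$. It is fully faithful by naturality of $\beta$.

Let $(Z,e)\in\mathcal L'$. Lemmas 2.2 and 4.2(1) give
$$Z=[Z^{M_S}M]=[MZ^{M_S}]\qquad\text{for every profile }S.\tag{2}$$

Suppose $Z\notin\mathcal T$. Then some $\xi\in Z$ has distance greater than some $\delta>0$ from every $Z^{B_n}$. By (F1), there are unitaries $u_n\in B_n$ with $\|u_n\xi-\xi u_n\|>\delta$. By Kaplansky density, we may take $u_n$ supported on a finite set $F_n\subset\Lambda_{>n}$.

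Each column meets only finitely many of the sets $F_n$, so some profile $S$ contains them all. For $\zeta\in Z^{M_S}$, $x\in A_m$ and $n\ge m$, we have $u_n\zeta x=\zeta xu_n$. By (2), the vectors $\zeta x$ span a dense subspace. So $\|u_n\xi-\xi u_n\|\to0$, a contradiction. Thus $Z\in\mathcal T$.

Both $e$ and $\beta_{-,Z}^{-1}$ are now half-braidings of $Z$ with $\mathcal L$. By Lemma 2.2, they agree on $\zeta\boxtimes\eta$ whenever $\zeta\in Z^{M_S}$ and $\eta\in H^{Q_S}$ is bounded. By (2) and Lemma 4.2(2), these vectors generate $Z\boxtimes H$ as $S$ varies. So the two half-braidings are equal. ∎

## 5. The center

**Proposition 5.1.** *Suppose $Y\in\mathcal T$ and $Y=[Y^{A_m}M]$ for all $m$. Then $Y$ is a countable direct sum of bimodules $H_a$ with $a$ simple.*

*Proof.* Put $\mathbf H=\bigoplus_{a\text{ simple}}H_a^{\oplus\infty}$. Since the summands are irreducible, it suffices to embed $Y$ in $\mathbf H$. The hypotheses pass to sub-bimodules. By (F4), we may therefore assume $Y=[M\xi M]$, where $\xi\in Y^{B_n}$ is bounded.

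*Step 1: restriction to $B_m$.* Let $E\subset\Lambda_{\le m}$ be finite and put $U=X_E$. Placing $E$ last in the ordering identifies $\mathcal M_{E\cup\Lambda_{>m}}(1,b)$ with $\mathcal M_{>m}(U,Ub)$. By (1), this respects both actions of $B_m$. Frobenius reciprocity, $f\mapsto(f\otimes1_{\bar U})(1\otimes\bar\rho)$, then gives an isomorphism of $B_m$-bimodules
$$L^2\mathcal M_{E\cup\Lambda_{>m}}(1,b)\cong L^2\mathcal M_{>m}(1,Ub\bar U)=H_{Ub\bar U}^{A_m}.\tag{3}$$
As $E$ grows, the left sides exhaust $H_b$. So $\mathbf H$ embeds in $\mathbf H^{A_m}$ as a $B_m$-bimodule.

*Step 2: $Y$ embeds in $\mathbf H$ as a $B_n$–$M$ bimodule.* Take $m=n$ and $b=1$ above, and put $Q=M_{E\cup\Lambda_{>n}}\cong\mathcal M_{>n}(U,U)$. By (3), $B_n\subset Q$ is a finite index subfactor. So it has a finite Pimsner–Popa basis [PP], that is, elements $q_j\in Q$ with $x=\sum_jq_j\mathbb E_{B_n}(q_j^*x)$ for all $x\in Q$. The $B_n$–$M$ bimodule map
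$$L^2Q\boxtimes_{B_n}L^2M\to Y,\qquad x\boxtimes y\mapsto x\xi y=\sum_jq_j\,\xi\,\mathbb E_{B_n}(q_j^*x)\,y,$$
is therefore bounded. Its source is $H_{U\bar U}$, by (3) and (F3). As $E$ grows, the ranges span $Y$. Now apply (F4).

*Step 3: extension to $M$.* Let $m\ge n$. By Steps 1 and 2, the $B_m$-bimodule $Y^{A_m}\subset Y$ embeds in $\mathbf H^{A_m}$. Tensor this embedding with $L^2M$ over $B_m$. By (F3), we obtain an isometry
$$v_m:Y\to\mathbf H$$
that is right $M$-linear and left linear for both $A_m$ and $B_m$.

Each column algebra lies in $A_m$ or in $B_m$, so $v_m$ is left $P$-linear. Hence $v_nv_m^*$ is a $P$–$M$ bimodule endomorphism of $\mathbf H$. By Proposition 3.4, it is left $M$-linear. Thus $v_n=(v_nv_m^*)v_m$ is left $A_m$-linear for every $m\ge n$. It is therefore an embedding of $M$-bimodules. ∎

## 6. Proof of Theorem A

By Theorem 4.3, $\mathcal T\subset\mathrm{Bim}(M)$ is a bicommutant category. By Corollary 2.3, its center is the full subcategory $\mathcal T\cap\mathcal L$ with braiding $\beta$. Propositions 3.4 and 5.1 identify this braided category with $\mathrm{Hilb}(\mathcal V)$. This proves the theorem in type II₁.

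For the other two types, we use $M\bar\otimes R\cong R$, which follows from the uniqueness theorems of Connes and Haagerup. The tensor functor $Y\mapsto\hat Y=Y\otimes L^2R$ from $\mathrm{Bim}(M)$ to $\mathrm{Bim}(M\bar\otimes R)$ is fully faithful. So the image $\hat{\mathcal T}$ has the same center as $\mathcal T$. It remains to show that it is a bicommutant category.

A half-braiding with $\hat{\mathcal T}$ is a half-braiding of the underlying $M$-bimodule with $\mathcal T$ that commutes with both actions of $R$. By Corollary 2.3 and naturality of $\beta$, the commutant $\hat{\mathcal T}'$ is thus the full subcategory of those $H$ whose underlying $M$-bimodule $H_0$ lies in $\mathcal L$. It contains
$$\Omega=L^2M\otimes L^2R\otimes L^2R,$$
with $R$ acting on the two outer sides.

Let $(Z,e)\in\hat{\mathcal T}''$. Consider $e_\Omega:Z\otimes L^2R\to L^2R\otimes Z$. By naturality for the inner actions of $R$ on $\Omega$, it intertwines the $R$-bimodule structures of the first factors, and also those of the second factors. Since $L^2R$ is an irreducible $R$-bimodule, $Z\cong\hat Y$ for some $M$-bimodule $Y$.

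Restrict $e$ to $\hat{\mathcal L}$. Theorem 4.3 shows that $Y\in\mathcal T$, and that $e$ agrees on $\hat{\mathcal L}$ with the canonical half-braiding $e'$ of $\hat Y$.

The unitary $(e'_\Omega)^{-1}e_\Omega$ commutes with all four actions of $R$. It therefore equals $\phi\boxtimes1$ for a unitary endomorphism $\phi$ of $\hat Y$. Since $\Omega\boxtimes\Omega$ is a multiple of $\Omega$, naturality gives
$$e_{\Omega\boxtimes\Omega}=e'_{\Omega\boxtimes\Omega}(\phi\boxtimes1).$$
The hexagon identity gives the same formula with $\phi^2$ in place of $\phi$. So $\phi=1$.

Finally, for $H\in\hat{\mathcal T}'$ we have $\Omega\boxtimes H\boxtimes\Omega\cong\hat H_0\boxtimes\Omega$, and $e=e'$ on this object. The hexagon identity gives $1_\Omega\boxtimes e_H\boxtimes1_\Omega=1_\Omega\boxtimes e'_H\boxtimes1_\Omega$, so $e_H=e'_H$. Thus $\hat{\mathcal T}\to\hat{\mathcal T}''$ is essentially surjective. It is fully faithful because $\hat{\mathcal T}$ is full. ∎

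## 7. Proof of Theorem B

We recall the definitions from [CJP], as stated in [Ch, §2.3]. Let $Y$ be an $N$-bimodule of finite left and right dimension.

- $Y$ is *centrally trivial* if $\|x_l\xi-\xi x_l\|\to0$ for every $\xi\in Y$ and every bounded central sequence $(x_l)$ in $N$.
- $Y$ is *approximately inner* if there are finitely many sequences $(b_i^{(l)})_l$ of bounded vectors with the following three properties. The elements $\langle b_i^{(l)},b_i^{(l)}\rangle_N$ are uniformly bounded. For all $x\in N$, $\|xb_i^{(l)}-b_i^{(l)}x\|\to0$. For all bounded $\xi\in Y$,
$$\sum_ib_i^{(l)}\langle b_i^{(l)},\xi\rangle_N\to\xi.$$

The category $\tilde\chi(N)$ consists of the bimodules with both properties. If $(y_j)$ is a basis of $Y'$ as a right module, the braiding $Y\boxtimes Y'\to Y'\boxtimes Y$ is
$$\lim_l\sum_{i,j}|y_j\boxtimes b_i^{(l)}\rangle\langle b_i^{(l)}\boxtimes y_j|,\tag{4}$$
and it does not depend on the choices. The arguments below apply equally to ordinary limits and to limits along a free ultrafilter.

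### Construction and spectral gap

Keep the factor $M$ of Section 3. Let
$$\mathcal K=\bigoplus_{n\ge0,\ j\ge1}K_{B_n},$$
with generating vectors $k_{n,j}$. On the Fock space $\bigoplus_{t\ge0}\mathcal K^{\boxtimes t}$, define
$$\ell_{n,j}\xi=k_{n,j}\boxtimes\xi,\qquad r_{n,j}\xi=\xi\boxtimes k_{n,j},\qquad s_{n,j}=\ell_{n,j}+\ell_{n,j}^*.$$
Let $N$ be the von Neumann algebra generated by $M$ and all the $s_{n,j}$.

This is Shlyakhtenko's $M$-valued semicircular system with the trace-symmetric covariances $\mathbb E_{B_n}$. We use the following facts from [Sh] (see also [KV, §3]). The vacuum is a cyclic tracial vector, so the Fock space is $L^2N$. Right multiplication by $s_{n,j}$ is $s_{n,j}^{\mathrm{op}}=r_{n,j}+r_{n,j}^*$.

Let $C_n$ be the von Neumann algebra generated by $A_n$ and the $s_{n',j}$ with $n'\le n$. The algebras $C_n$ increase and generate $N$, and $C_n$ commutes with $B_n$. Let $q_n$ be the projection of $L^2N$ onto $L^2B_n$.

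**Lemma 7.1.** *Put $\Delta_{n,m}=\frac1{2m}\sum_{j=1}^m(s_{n,j}-s_{n,j}^{\mathrm{op}})^2$. On $L^2N$,*
$$\|\Delta_{n,m}-(1-q_n)\|\le7/\sqrt m.$$

*Proof.* Drop the index $n$ from $\ell$ and $r$. We have
$$\ell_i^*\ell_j=r_i^*r_j=\delta_{ij},\qquad\ell_j^*r_j=r_j\ell_j^*+q_n.$$
The term $q_n$ comes from degree zero, where $\ell_j^*r_jx=\mathbb E_{B_n}(x)$.

Expanding $(\ell_j+\ell_j^*-r_j-r_j^*)^2$ with these relations gives $2(1-q_n)$ plus fourteen signed monomials. Each monomial, or its adjoint, has the form $\ell_jz_j$ or $r_jz_j$ with $\|z_j\|\le1$. By orthogonality of the ranges, its sum over $j\le m$ has norm at most $\sqrt m$. ∎

The lemma has three consequences.

- $(L^2N)^{C_n}=L^2B_n$, so $C_n'\cap N=B_n$. For $n=0$ this puts the center of $N$ inside $M$. Hence $N$ is a II₁ factor.
- Every bounded central sequence $(x_l)$ in $N$ satisfies $\|x_l-\mathbb E_{B_n}(x_l)\|_2\to0$ for each $n$.
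- Every bounded sequence with $x_n\in B_n$ is central in $N$. Each $B_n$ contains a unital copy of $M_2(\mathbb C)$, so $N$ is McDuff.

We will also use one simple observation. Suppose a bounded right $N$-linear map sends a right-generating set of $C_n$-central vectors to $C_n$-central vectors. Then it is left $C_n$-linear.

### The functor $\mathcal V\to\tilde\chi(N)$

Put $\tilde H_a=H_a\boxtimes_ML^2N$. By (F3), for each $n\ge0$,
$$\tilde H_a=H_a^{A_n}\boxtimes_{B_n}L^2N.$$
Let $C_n$ act on the left through the second factor. These actions are compatible because $H_a^{A_{n+1}}\subset H_a^{A_n}$. On $A_n$ they agree with the left action coming from $H_a$.

Let $(\eta_i^{(n)})$ be a basis of $H_a$ supported in $\Lambda_{>n}$. The action of $x\in C_n$ has canonical trace
$$\sum_i\tau\big(\eta_i^{(n)*}\eta_i^{(n)}x\big)=d(a)\,\tau(x).\tag{5}$$
Here we used $\tau(bx)=\tau(b)\tau(x)$ for $b\in B_n$, which holds because $x$ commutes with the factor $B_n$. By (5), the action of $\bigcup_nC_n$ extends normally to $N$. So $\tilde H_a$ is an $N$-bimodule.

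Morphisms of $\mathcal V$ and the unitaries $\mu$ induce right $N$-linear maps $\tilde H_a\to\tilde H_b$ and $\tilde H_a\boxtimes_N\tilde H_b\to\tilde H_{ab}$. They are left $N$-linear by the observation above. Thus $a\mapsto\tilde H_a$ is a unitary tensor functor. In particular, each $\tilde H_a$ is dualizable, so it has finite left and right dimension.

By (F2), $\tilde H_a^{C_0}=H_a\boxtimes1$. A bimodule map $\tilde H_a\to\tilde H_b$ therefore restricts to an $M$-bimodule map $H_a\to H_b$, which determines it. So the functor is fully faithful.

*Approximate innerness.* For each $n$, the $\lceil d(a)\rceil$ vectors $b_i^{(n)}=\eta_i^{(n)}\boxtimes1$ form a $C_n$-central basis of $\tilde H_a$. For $x\in N$ we have $\|b_i^{(n)}x\|\le\|x\|_2$, and (5) gives $\|xb_i^{(n)}\|\le d(a)^{1/2}\|x\|_2$. Approximating $x$ by elements of $\bigcup_nC_n$ shows that $\tilde H_a$ is approximately inner.

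*Central triviality.* The vectors $\xi\boxtimes y$, with $\xi\in\mathcal M_{\le n}(1,a)$ and $y\in C_n$, are $B_n$-central. As $n$ varies they span a dense subspace. Central sequences lie asymptotically in each $B_n$, so $\tilde H_a$ is centrally trivial.

*The braiding.* In (4), use the vectors $b_i^{(n)}$ for $\tilde H_a$, and a basis $(y_j)$ supported in $\Lambda_1$ for $\tilde H_b$. For $n\ge1$, Propositions 2.1 and 3.4 show that the image of $c_{a,b}$ sends $b_i^{(n)}\boxtimes y_j$ to $y_j\boxtimes b_i^{(n)}$. The vectors $b_i^{(n)}\boxtimes y_j$ form a basis. So every term of the sequence in (4) equals the image of $c_{a,b}$, and the functor is braided.

### Essential surjectivity

Let $Y\in\tilde\chi(N)$, with vectors $b_i^{(l)}$ as in the definition. Put $Y_n=Y^{C_n}$. We first show that $Y=[Y_nN]$.

For bounded $\xi\in Y$, put $m_i^{(l)}=\langle b_i^{(l)},\xi\rangle_N$. These elements are uniformly bounded. For $x,x'\in N$,
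$$\langle\xi,x\xi x'\rangle=\lim_l\sum_i\langle\xi,b_i^{(l)}xm_i^{(l)}x'\rangle=\lim_l\sum_i\tau\big(m_i^{(l)*}xm_i^{(l)}x'\big).$$
Hence, for $t$ in the algebraic tensor product $N\odot N^{\mathrm{op}}$,
$$\|t\xi\|^2=\lim_l\sum_i\|t\,m_i^{(l)}\|_2^2\le\|t\|_{B(L^2N)}^2\,\|\xi\|^2.$$

So the action on $Y$ extends to the C\*-algebra generated by $N$ and $N^{\mathrm{op}}$ on $L^2N$. By Lemma 7.1, this algebra contains $q_n$. Let $p_n$ be the image of $q_n$ in $B(Y)$. Since $(x-x^{\mathrm{op}})q_n=0$ for $x\in C_n$, the range of $p_n$ lies in $Y_n$.

For each fixed $m$, we have $\Delta_{n,m}b_i^{(l)}\to0$ along $l$. Lemma 7.1 then gives $(1-p_n)b_i^{(l)}\to0$. Thus
$$\xi=\lim_l\sum_i(p_nb_i^{(l)})\,m_i^{(l)}\in[Y_nN].$$
By (F3), it follows that
$$Y\cong Y_n\boxtimes_{B_n}L^2N\qquad(n\ge0).\tag{6}$$

The space $Y_0$ is an $M$-bimodule, because $C_0$ commutes with $M$. We check that it satisfies both hypotheses of Proposition 5.1.

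First, taking $C_0$-central vectors in (6) gives $Y_0=[Y_nM]$. Since $Y_n\subset Y_0^{A_n}$, we get $Y_0=[Y_0^{A_n}M]$.

Second, $\bigcup_nY^{B_n}$ is dense in $Y$. Otherwise (F1) would give a vector $\xi$ and unitaries $u_n\in B_n$ with $\inf_n\|u_n\xi-\xi u_n\|>0$, which contradicts central triviality. The projection $Y\to Y_0$ is $M$-bimodular, so $Y_0\in\mathcal T$.

Therefore $Y_0$ is a direct sum of bimodules $H_b$ with $b$ simple. By (6), its right $M$-dimension equals the right $N$-dimension of $Y$, which is finite. Each $d(b)$ is at least $1$, so the sum is finite. Thus $Y_0\cong H_a$ for some $a\in\mathcal V$.

The induced right $N$-linear unitary
$$Y\cong Y_0\boxtimes_ML^2N\longrightarrow\tilde H_a$$
sends $Y_n$ into $H_a^{A_n}\boxtimes1$, which consists of $C_n$-central vectors. So it is left $C_n$-linear for every $n$, and hence is an isomorphism of $N$-bimodules. This proves Theorem B. ∎
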